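\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\jj}{\langle j\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\Dd}{D^\dagger}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The exact Sobolev range on worm domains]{On Worm Domains and the Exact Sobolev Range of their Bergman Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smoothly bounded pseudoconvex worm domains in $\C^{n+1}$ over every convex body of $\R^n$. We prove that Condition R fails on all of them, and on all the $3$-dimensional worm domains of Krantz, Peloso and Stoppato. We also find the exact range of Sobolev spaces preserved by the Bergman projection, when $n\le2$ or the body is strictly convex. In particular, Barrett's exponent for the Diederich--Forn{\ae}ss worm is sharp.
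\end{abstract}

\maketitle

\section{Introduction}

The worm domain $\Omega_\mu\subset\C^2$ of Diederich and Forn{\ae}ss \cite{DF} is a smoothly bounded pseudoconvex domain whose boundary winds around the annulus $\{z=0,\ |\log|w|^2|\le\mu\}$. Following work of Kiselman \cite{Ki}, Barrett \cite{Ba} proved that its Bergman projection $P$ is unbounded on the Sobolev space $W^s=W^{s,2}$ for $s\ge\pi/(2\mu)$. Christ \cite{Ch} then proved that Condition R fails, that is, $P$ does not preserve $C^\infty(\overline\Omega_\mu)$. In the positive direction, the theorem of Berndtsson and Charpentier \cite{BC} and Liu's computation of the Diederich--Forn{\ae}ss index \cite{Liu} give boundedness for $s<\pi/(4\mu+2\pi)$. We know of no better range in the literature; see \cite{Ha} for a discussion of the gap, and \cite{MP} for a survey.

There are several constructions in higher dimensions. Barrett and \c{S}ahuto\u{g}lu \cite{BaSa} keep the annulus and increase its codimension. Krantz, Peloso and Stoppato \cite{KPS} introduce a class $\mathscr C_\mu$ of domains in $\C^3$ winding around a set that contains a product of two annuli. Their main result \cite[Theorem 3.11]{KPS} is that $\mathscr C_\mu$ is not empty. They also obtain that $P$ is unbounded on $W^s$ for $s\ge\nu=\pi/(2\mu)$, when $\mu>\pi/2$ \cite[Theorem 4.6]{KPS}. Calamai and Dall'Ara \cite{CD} construct worms around any strongly pseudoconvex domain in a Stein manifold, and ask whether nontrivial winding obstructs global regularity. None of these three papers proves the failure of Condition R, or a matching positive estimate.

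Here we consider the domains of \cite{KPS} in every dimension. The set around which they wind is described by a convex body $K\subset\R^n$, the \emph{core}. We show that every $K$ occurs, and we attach to $K$ two explicit exponents $\nu_*(K)\le\nu(K)$. The Bergman projection is bounded on $W^s$ for $s<\nu_*(K)$, provided $K$ is the whole zero set of the function that caps off the domain. It is always unbounded for $s\ge\nu(K)$. For $s>\nu(K)$ the Bergman kernel itself fails to lie in $W^s$, so Condition R fails. The two exponents coincide in $\C^2$ and in $\C^3$. In every dimension, $\nu_*(K)$ is the best bound that depends on $K$ alone.

Two ideas are taken from earlier work. The obstruction comes from the zeros of a Laplace transform, detected by scaling, as in \cite{Ki,Ba}. The failure of Condition R is deduced from an a priori estimate that holds off a discrete set of exponents, as in \cite{Ch}. Our proof of that estimate is different from Christ's. We expand in Taylor series on the disks that make up the domain, which turns $\db$ into a differential-difference operator and the Sobolev norm into a weight on the Taylor index. The estimates can then be made uniform over all Fourier modes, as the positive result requires.

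Section~\ref{s2} defines the domains. Section~\ref{s3} constructs them over a prescribed core. Section~\ref{s4} states the results on the Bergman projection and computes the exponents. Section~\ref{s5} collects the tools, and Section~\ref{s6} contains the proofs.

\section{Basic construction}\label{s2}

Fix $n\ge1$ and $a\in\R^n\setminus\{0\}$. For $(z,w)\in\C\times(\C^*)^n$ put $t=(\log|w_1|^2,\dots,\log|w_n|^2)$ and $h=a\cdot t$. We use $h$ both for this linear function and for its values. A convex body is a compact convex set with nonempty interior.

\begin{definition}
A smooth function $\eta:\R^n\to[0,\infty)$ is \emph{admissible} if:
\begin{enumerate}[(I)]
\item $B=\{\eta<1\}$ is nonempty and connected, $\{\eta\le1\}$ is compact, and $\nabla\eta\ne0$ on $\{\eta=1\}$;
\item at each point of $\overline B$, for all $\alpha\in\C^n$,
\[C_\eta(\alpha):=\sum_{k,l}\eta_{kl}\alpha_k\bar\alpha_l+\eta|a\cdot\alpha|^2-2\Im\big((\nabla\eta\cdot\alpha)\,\overline{a\cdot\alpha}\big)\ge0 .\]
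\end{enumerate}
The associated worm domain is
\[\Omega=\{\rho<0\},\qquad\rho=|z-e^{ih}|^2-1+\eta(t).\]
We put $E=\eta^{-1}(0)$. A \emph{core} is a connected component of $E$ with nonempty interior.
\end{definition}

By (I), $\Omega$ is smoothly bounded. The domain $\Omega_\mu$ has $n=1$, $a=1$ and $E=[-\mu,\mu]$. The class $\mathscr C_\mu$ is the case $n=2$, $a=(1,1)$ and $E\supseteq[-\mu,\mu]^2$. In that case $C_\eta$ is the form used in \cite[Theorem 3.2]{KPS}.

\begin{lemma}\label{slices}
The slices $B_h=\{t\in B:a\cdot t=h\}$ are convex. The set $E$ has finitely many components. They are convex and have disjoint images under $h$.
\end{lemma}

\begin{proof}
For real $\alpha$, (II) reads $\partial_\alpha^2\eta+(a\cdot\alpha)^2\eta\ge0$. So $\eta$ is convex on segments in $\overline B$ orthogonal to $a$. Among the pairs $t,t'\in B$ with $h(t)=h(t')$, those with $[t,t']\subset B$ therefore form an open and closed set. It follows that the components of the slices are convex, and that they form a connected Hausdorff $1$-manifold on which $h$ is a local homeomorphism. Such a map is injective, so each slice is convex. Hence so is each slice of $E$.

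By Sturm comparison, $\eta$ vanishes on the segment joining any two sufficiently close points of $E$. Thus $E$ has finitely many components, each locally convex, hence convex by the Tietze--Nakajima theorem.
\end{proof}

\section{Study of pseudoconvexity}\label{s3}

We use the coordinates $(z,\log w)$. As in \cite{DF,KPS}, for a local branch of $F=a\cdot\log w$ we have
\[e^{2\Im F}\rho=|ze^{-iF}|^2-2\Re(ze^{-2iF})+e^{2\Im F}\eta .\]
Hence the Levi form of $\rho$ on a complex tangent vector $(v_0,v')\in\C\times\C^n$ is
\begin{equation}\label{levi}
|v_0-iz\,a\cdot v'|^2+C_\eta(v'),
\end{equation}
and $\Omega$ is pseudoconvex. Since $C_\eta$ is \emph{linear} in $\eta$, examples can be added together.

\begin{theorem}\label{exist}
For every convex body $K\subset\R^n$ there is a convex admissible $\eta$, with $C_\eta\ge0$ on all of $\R^n$, such that $\eta^{-1}(0)=K$.
\end{theorem}

\begin{proof}
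Let $\chi$ vanish on $(-\infty,0]$ and satisfy $\chi'(y)=e^{|a|^2y-1/y}$ for $y>0$. Then $\chi''\ge|a|^2\chi'$. Write $K$ as the intersection of a sequence of balls $|t-p_k|\le r_k$, and set $\eta_k=\chi(|t-p_k|^2-r_k^2)$. With $X=|(t-p_k)\cdot\alpha|$,
\[C_{\eta_k}(\alpha)\ge4\chi''X^2+2\chi'|\alpha|^2-4\chi'|a||\alpha|X\ge0 .\]
If $c_k>0$ decrease fast enough, $\eta=\sum c_k\eta_k$ is smooth, convex and proper, and its zero set is $K$. So (I) and (II) hold.
\end{proof}

In particular $E$ can be exactly the square $[-\mu,\mu]^2$. In the examples of \cite[Theorem 3.11]{KPS} it is strictly larger.

\section{Study of the Bergman projection}\label{s4}

\begin{definition}
For a convex body $K$ and $j\in\R^n$, set
\[G_j(\lambda)=\int_Ke^{j\cdot t+2\lambda a\cdot t}\,dt,\qquad
\nu(K)=\inf\{|\Im\lambda|:\ G_j(\lambda)=0\text{ for some }j\in\Z^n\}.\]
Let $\ell(K)$ be the largest length of $h(\Sigma)$ over all segments $\Sigma\subset\partial K$. Put $\nu_*(K)=\min\{\nu(K),\pi/\ell(K)\}$, where $\pi/0=\infty$.
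\end{definition}

Let $P$ and $\mathcal K$ be the Bergman projection and kernel of $\Omega$.

\begin{theorem}\label{irreg}
Let $K$ be a core of an admissible function $\eta$.
\begin{enumerate}[(i)]
\item $P$ is unbounded on $W^s(\Omega)$ for $s\ge\nu(K)$.
\item For each $s>\nu(K)$ there is a holomorphic function $g\not\equiv0$ on $\Omega$ such that $\mathcal K(\cdot,Z)\notin W^s(\Omega)$ whenever $g(Z)\ne0$.
\end{enumerate}
In particular $P(C_c^\infty(\Omega))\not\subset W^s(\Omega)$ for $s>\nu(K)$. Condition R fails, and the $\db$-Neumann operator on $(0,1)$-forms is not globally regular.
\end{theorem}

\begin{theorem}\label{reg}
Let $K$ be a convex body. For every admissible $\eta$ with $\eta^{-1}(0)=K$, the projection $P$ is bounded on $W^s(\Omega)$ for $0\le s<\nu_*(K)$. For some such $\eta$, it is unbounded for all $s\ge\nu_*(K)$.
\end{theorem}

We prove both theorems in Section~\ref{s6}. First we study the exponents. If $h(K)=[h_-,h_+]$, then
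\begin{equation}\label{asym}
G_j(\xi+i\sigma)/G_j(\xi)\to e^{2i\sigma h_\pm}\qquad(\xi\to\pm\infty),
\end{equation}
locally uniformly in $\sigma$. So $G_j$ has finitely many zeros in each horizontal strip. It does have zeros, by Hadamard's theorem, since it is of exponential type and $\log G_j$ is strictly convex on $\R$. It has none where $|2h\Im\lambda|<\pi/2$ on $K$. Thus $0<\nu(K)<\infty$.

\begin{proposition}\label{expo}
\begin{enumerate}[(a)]
\item Suppose that a line $\mathcal L\ni t_0$ meets $K$ in a segment $\Sigma$ with $|h(\Sigma)|>0$. Suppose also that $e\cdot(t-t_0)\le-c\dist(t,\mathcal L)$ on $K$, for some $e\perp\mathcal L$ and $c>0$. Then $\nu(K)\le\pi/|h(\Sigma)|$.
\item If $n\le2$, or if $K$ is strictly convex, then $\nu_*(K)=\nu(K)$.
\item If $n=2$, then $\nu(K)\le2\pi/|h(K)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For large $r$, choose $j\in\Z^n$ and $\xi\in\R$ so that $v=j+2\xi a$ is orthogonal to $\mathcal L$ and $v=re+O(1)$. Write $t=t(h)+y/r$, with $t(h)\in\mathcal L$ and $y\perp a$. Up to a positive factor, $G_j(\xi+\lambda)$ equals
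\[\int e^{2\lambda h}\int_{a^\perp\cap\,r(K-t(h))}e^{v\cdot y/r}\,dy\,dh .\]
The inner integrand is at most $e^{-c'|y|}$. The tangent cone of $K$ is the same at all interior points of $\Sigma$. So, as $r\to\infty$, the expression tends to a positive multiple of $\int_{h(\Sigma)}e^{2\lambda h}dh$. This vanishes at $i\pi/|h(\Sigma)|$, and Hurwitz's theorem applies.

(b) If $n=2$, apply (a) to the edges of $K$. In the other cases $\ell(K)=0$.

(c) We may assume $h(K)=[0,L]$. Then $G_0(p/2)=F(p)=\int_0^Le^{ph}\omega(h)\,dh$, with $\omega$ concave. For $p=x+iy$ and $y=4\pi/L$, two integrations by parts give
\[\Re(p^2F(p))-x^2F(x)=\int e^{xh}(\cos yh-1)\,\omega''(dh)\ge0 .\]
If $F$ had no zero in $0\le\Im p\le y$, then by \eqref{asym} a continuous argument of $p^2F(p)$ would run from $2\pi$ to $4\pi$ along $\Im p=y$. This is impossible when $\Re(p^2F)\ge0$.
\end{proof}

\begin{corollary}
Suppose that $E=K$ is a convex body, and that $n\le2$ or $K$ is strictly convex. Then $P$ is bounded on $W^s(\Omega)$, $s\ge0$, if and only if $s<\nu(K)$. The exact range is $0\le s<\pi/(2\mu)$ both for $\Omega_\mu$ and for the domains of $\mathscr C_\mu$ with $E=[-\mu,\mu]^2$. Every $\Omega\in\mathscr C_\mu$ has a core with $\nu(K)\le\pi/(2\mu)$, and fails Condition R.
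\end{corollary}

\begin{proof}
For $K=[-\mu,\mu]^n$ and $a=(1,\dots,1)$ we have
\[G_j(\lambda)=\prod_k\frac{2\sinh\mu(j_k+2\lambda)}{j_k+2\lambda},\]
so $\nu(K)=\pi/(2\mu)$. For $\Omega\in\mathscr C_\mu$, the core containing the square has $|h(K)|\ge4\mu$. Now combine Theorems~\ref{irreg} and~\ref{reg} with Proposition~\ref{expo}.
\end{proof}

\section{Tools}\label{s5}

From now on $K$ is a fixed core, $I=h(B)$, and $I_K$ is the interior of $h(K)$. We write $\jj=1+|j|$. Constants are independent of $j$ unless we say otherwise.

\subsection{Taylor expansion in the disks}
Multiplying functions by $w_1\cdots w_n$, we may replace Lebesgue measure by $dA(z)\,dt\,d\theta$, where $\theta=\arg w$. We use the flat metric of the coordinates $(z,\log w)$. Put $\tau=1-ze^{-ih}$, so that $\Omega=\{|\tau|^2<1-\eta\}$.

For $j\in\Z^n$ write $j=2Ja+j'$ with $j'\perp a$. Let $\cF_j\subset L^2(\Omega)$ consist of the functions
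\[w^je^{-Jh-ih}\sum_{m\ge1}p_m(h)\,\tau^{m-1},\]
which we identify with the sequences $p=(p_m)$. Up to a constant factor, which we normalize to $1$,
\[\|p\|^2=\sum_m\frac1m\int_I|p_m|^2\omega_m\,dh,\qquad
\omega_m(h)=\int_{B_h}(1-\eta)^me^{j'\cdot t}\,d\sigma ,\]
where $dt=d\sigma\,dh$. Since $\partial_h\tau=i(1-\tau)$ at fixed $z$, we have $\db p=(Dp)\,\db h$, where
\[(Dp)_m=p_m'-Jp_m+im(p_{m+1}-p_m).\]

Conversely, suppose that $f\in L^2$ is in the Fourier mode $j$ with respect to $\theta$, and that $\db f=g\,\db h$ with $g\in\cF_j$. Then $f$ is holomorphic in $z$, and its Taylor coefficients are constant on the slices $B_h$, which are connected. So $f\in\cF_j$ and $Df=g$. In particular $A^2(\Omega)$ is the orthogonal sum of the spaces $\cF_j\cap\ker D$. If $\Pi_j$ is the projection onto $\cF_j$, then $P=\sum_jP\Pi_j$ and $P\Pi_j=\Pi_jP$.

\begin{lemma}\label{sob}
For $s\ge0$ we have $\sum_j\|(m+\jj)^s\Pi_jf\|^2\le C\|f\|_{W^s}^2$. The reverse inequality holds for $f\in A^2(\Omega)$.
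\end{lemma}

\begin{proof}
The rotations of $\tau$ and $w$ define a smooth, volume preserving torus action on $\overline\Omega$. The $m$th term of $\cF_j$ has character $(m-1,j)$. This gives the first claim for integers $s$, and interpolation gives it for all $s$.

For the second claim, fix an integer $k>2s$. For harmonic $u$ one has (see \cite[\S4]{JK})
\[\|u\|_{W^s}\le C\sum_{|\gamma|\le k}\big\||\rho|^{k-s}\partial^\gamma u\big\|,\qquad
\big\||\rho|^{c+1}\nabla u\big\|\le C\big\||\rho|^cu\big\|\quad(c\ge0).\]
It thus suffices to bound $\jj^{k-l}\||\rho|^{k-s}\partial_z^lu\|$ by $C\|(m+\jj)^su\|$, for $0\le l\le k$ and $u\in\cF_j\cap\ker D$. The second inequality, applied to the $\theta$-derivatives, gives $\||\rho|^cu\|\le C\jj^{-c}\|u\|$ for integers $c$. H\"older's inequality extends this to all $c\ge0$. This settles the case $l\le k-s$.

If $l>k-s$, integrate over the disks $|\tau|<R=\sqrt{1-\eta}$. The operator $|\rho|^{k-s}\partial_z^l$ keeps the terms orthogonal and multiplies the norm of the $m$th one by at most $Cm^{l-k+s}R^{2k-2s-l}$. Finally $2k-2s-l\ge0$ and $\jj^{k-l}m^{l-k+s}\le(m+\jj)^s$.
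\end{proof}

\subsection{Estimates for the adjoint}
For sequences $q$, with the convention $q_0=0$, put
\[(p,q)=\sum_m\frac1m\int_Ip_m\bar q_m\,dh,\qquad\|q\|_*^2=\sum_m\frac1m\int_I\frac{|q_m|^2}{\omega_m}\,dh .\]
The formal adjoint of $D$ for this pairing is
\[(\Dd q)_m=-q_m'-Jq_m+im(q_m-q_{m-1}).\]
A \emph{test sequence} has finitely many nonzero terms, all in $C_c^\infty(I)$. We write $[q]=\|\Dd q\|_*$.

We use H\"ormander's theorem in the following form \cite{De}. Let $\varphi$ be smooth and plurisubharmonic on a bounded pseudoconvex open set, and let $\db\alpha=0$ and $i\bar\alpha\wedge\alpha\le\Theta\,i\partial\db\varphi$. Then the solution of $\db f=\alpha$ of least norm in $L^2(e^{-\varphi})$ satisfies $\int|f|^2e^{-\varphi}\le\int\Theta e^{-\varphi}$.

\begin{lemma}\label{horm}
Let $q$ be a test sequence.
\begin{enumerate}[(a)]
\item If $\varphi=\varphi(h)$ and $\varphi''>0$, then $\|\sqrt{\varphi''}e^{\varphi/2}q\|_*\le\|e^{\varphi/2}\Dd q\|_*$.
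\item Let $O\Subset B$ be open and convex. Let $\Phi(t)>0$ be smooth near $\overline O$, with Hessian $-\Phi\varkappa^2\,a\otimes a$, where $\varkappa=\varkappa(t)>0$. Define $\omega_m^O$ and $\omega_m^\varkappa$ by inserting the factors $1_O$ and $1_O\varkappa^{-2}$ in the integral defining $\omega_m$. If $q$ is supported in $h(O)$, then
\[\sum_m\frac1m\int\frac{|q_m|^2}{\omega_m^\varkappa}\le\sum_m\frac1m\int\frac{|(\Dd q)_m|^2}{\omega^O_m}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $Df=g$, then $(g,q)=(f,\Dd q)$. So (a) follows by duality from H\"ormander's theorem for $\alpha=g\,\db h$.

For (b) we use the device of \cite{BC} on $\Omega\cap\{t\in O\}$. Put $\varphi=-\log\Phi$, so that
\[i\partial\db\varphi=i\partial\varphi\wedge\db\varphi+\varkappa^2i\partial h\wedge\db h .\]
Let $f$ be the least solution of $\db f=g\,\db h$ in $L^2(e^{-\varphi})$. Then $e^\varphi f$ is the least solution in $L^2(e^{-2\varphi})$ for the form $e^\varphi(g\,\db h+f\,\db\varphi)$. By Cauchy--Schwarz and H\"ormander's theorem,
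\[\int|f|^2\le\tfrac12\int\big(\varkappa^{-2}|g|^2+|f|^2\big).\]
Hence $\int|f|^2\le\int\varkappa^{-2}|g|^2$, and duality gives (b).
\end{proof}

Taking $\varphi''$ close to $1+|I_0|^{-1}1_{I_0}$ in (a), we get
\begin{equation}\label{thin}
\|q\|_*\le C[q],\qquad\|1_{I_0}q\|_*\le C|I_0|^{1/2}[q]\quad(I_0\subset I).
\end{equation}
Let $\cV$ be the completion of the test sequences in the norm $[\cdot]$. By the definition of $\ker D$, for each $f\in\cF_j$ there is $q\in\cV$ with
\begin{equation}\label{hodge}
\omega\,(Pf-f)=\Dd q .
\end{equation}

Away from $h(E)$ we gain a power of $m$.

\begin{lemma}\label{off}
For $\epsilon>0$ and $q\in\cV$,
\[\sum_m\int_{\dist(h,h(E))\ge\epsilon}\frac{|q_m|^2}{\omega_{m+1}}\,dh\le C_\epsilon\jj[q]^2 .\]
\end{lemma}

\begin{proof}
The function $\Dd q/\omega$ is orthogonal to $A^2(\Omega)$. So it equals $\db^*v$ for a $\db$-closed form $v=(v_0,v')$ with coefficients in mode $j$. Put $A=a\cdot v'$, and let $A_m(t)$ be the coefficients of the Bergman projection of $A$ on the disks, normalized as in $\cF_j$. Solving $Df=g$ shows that $(g,q)=\langle g,A\rangle$ for all $g\in\cF_j$. Thus $q_m=\int_{B_h}A_m(1-\eta)^me^{j'\cdot t}d\sigma$. By Cauchy--Schwarz, it suffices to prove that
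\begin{equation}\label{tr}
\sum_m\int_{B\cap\{\eta\ge\epsilon'\}}|A_m|^2(1-\eta)^{m-1}e^{j'\cdot t}\,dt\le C_{\epsilon'}\jj\,Q,
\end{equation}
where $Q=\|\db v\|^2+\|\db^*v\|^2$. We may assume that $v\in\operatorname{Dom}\db^*$ is smooth on $\overline\Omega$, since such forms are dense in the graph norm \cite[\S4.3]{CS}.

If $\phi\in C^1$ on the unit disk has Bergman projection $\sum\phi_m\tau^{m-1}$, Stokes' theorem gives
\[\phi_m=\frac1{2\pi}\int_0^{2\pi}\phi(e^{iy})e^{-i(m-1)y}\,dy-\frac1\pi\int\bar\tau^m\partial_{\bar\tau}\phi\,dA .\]
By Bessel's inequality and scaling, the left side of \eqref{tr} is therefore at most a constant times $\int_{\partial\Omega\cap\{\eta\ge\epsilon'\}}|A|^2+\|\partial_{\bar z}A\|^2$.

The Morrey--Kohn--H\"ormander identity \cite[\S4.3]{CS} and \eqref{levi} give
\[\|v\|^2+\|\overline\nabla v\|^2+\int_{\partial\Omega}|v_0-izA|^2\le CQ ,\]
where $\overline\nabla$ denotes all antiholomorphic derivatives. On $\partial\Omega$ we have $|z|\ge\eta/2$ and $\rho_zv_0+\nabla_t\rho\cdot v'=0$. As $|\rho_z|+|\nabla_t\rho|\ge c$ there, we get $|v_0|\le C|\nabla_t\rho||v|$. In mode $j$, the $k$th antiholomorphic derivative in $\log w$ is $\partial_{t_k}-j_k/2$. Hence the divergence theorem in $t$ yields
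\[\int_{\partial\Omega}|\nabla_t\rho|^2|v|^2\le C\big(\|v\|^2+\|v\|\|\nabla_tv\|\big)\le C\jj Q .\]
This proves \eqref{tr}.
\end{proof}

Let $\mathbb P_{m,h}$ be the probability measure $\omega_m^{-1}(1-\eta)^me^{j'\cdot t}d\sigma$ on $B_h$. For each neighborhood $O$ of $E$ there are $\epsilon,c,M_0>0$ such that
\begin{equation}\label{conc}
\mathbb P_{m,h}(B_h\setminus O)\le e^{-cm}\quad\text{if }\dist(h,h(E))\le\epsilon\text{ and }m\ge M_0\jj .
\end{equation}
Indeed, take $c_1$ with $\{\eta\le2c_1\}\subset O$. For $h$ near $h(E)$, the slices of $\{\eta<c_1\}$ have measure bounded below. So the probability is at most $Ce^{C|j|}((1-2c_1)/(1-c_1))^m$. Note also that $\omega_{m+1}/\omega_m$ is the mean of $1-\eta$ under $\mathbb P_{m,h}$.

\subsection{Weights}
Fix $s>0$. Fix a smooth $\chi(h)\in[0,1]$, equal to $1$ near $h(K)$ and to $0$ near $h(E\setminus K)$. If $E=K$, take $\chi\equiv1$. For a large constant $M$, put $N=M\jj$ and $x_m=\log^+(m/N)$. A \emph{weight} is a sequence
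\[d_m(h)=e^{s\chi(h)\min(x_m,b)}\,(1+\varepsilon|x_m-\beta|)^{-2},\]
where $b\in[0,\infty]$, $\beta\in\R$ and $0\le\varepsilon\le\frac12$. It is \emph{basic} if $\varepsilon=0$. A direct computation gives
\[d\Dd(d^{-1}y)=\Dd y-Ty,\qquad d^{-1}\Dd(dy)=\Dd y+\widetilde Ty ,\]
where
\[(Ty)_m=i\delta_{m-1}y_{m-1}-\frac{d_m'}{d_m}y_m,\qquad\delta_m=(m+1)\Big(\frac{d_{m+1}}{d_m}-1\Big),\]
and $\widetilde T$ is defined in the same way with $\tilde\delta_m=\delta_md_m/d_{m+1}$. The $\delta_m$ are uniformly bounded, and they vanish for $m\le N-1$.

\begin{lemma}\label{wt}
Given $\vartheta\in(0,1)$, there is a compact set $I'$ in the interior of $h(E)$ such that the following holds for all large $M$, all $j$ and all weights.
\begin{enumerate}[(a)]
\item $\|1_{I\setminus I'}Ty\|_*+\|1_{I\setminus I'}\widetilde Ty\|_*\le\vartheta[y]$ for $y\in\cV$.
\item On $I'$ we have $d'=0$, and $\omega_m\le(1+\vartheta)^2\omega_{m+1}$ for $m\ge N-1$.
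\item Let $f,q$ be as in \eqref{hodge}, and suppose that $U=dPf$ and $F=df$ have finite norm. Then $y=dq\in\cV$, and
\begin{equation}\label{id}
\omega(U-F)=\Dd y-Ty,\qquad(U,\Dd y+\widetilde Ty)=0,\qquad[y]\le C_*\|U-F\| .
\end{equation}
Here $C_*$ depends only on $\Omega$, $s$ and $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{conc}, the statements in (b) hold on an $\epsilon$-neighborhood of $h(E)$. Let $I'$ be $h(E)$ minus the open $\epsilon$-neighborhood of its boundary. By \eqref{thin}, that neighborhood contributes $C\epsilon^{1/2}[y]$ to (a). On the rest of $I\setminus I'$ we use Lemma~\ref{off}. Since $|d_m'/d_m|\le Cx_m$ and $x_m^2/m\le C/N$, the contribution is at most $C_\epsilon M^{-1/2}[y]$. Choosing first $\epsilon$ and then $M$ gives (a) and (b).

For (c), let $y$ be a test sequence and $\varphi=\lambda h^2$. By (b) and Lemma~\ref{horm}(a),
\[\|e^{\varphi/2}1_{I'}Ty\|_*\le C\lambda^{-1/2}\|e^{\varphi/2}\Dd y\|_* .\]
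Fix $\lambda$ large, and then use (a) with a sufficiently small value of $\vartheta$. We get $\|e^{\varphi/2}Ty\|_*\le\frac12\|e^{\varphi/2}\Dd y\|_*$. Hence $[dq]\le C_*\|d\Dd q\|_*$ for test sequences $q$. This extends to $q\in\cV$ by density if $b<\infty$, and then to $b=\infty$ by weak compactness. The first identity in \eqref{id} is now immediate. The second holds for every test sequence $y$, because $(Pf,\Dd(dy))=0$, and so for every $y\in\cV$.
\end{proof}

\begin{lemma}\label{coer}
Let $E=K$, $\gamma<1$ and $M\ge M(\gamma)$. Let $d$ be a basic weight with $b<\infty$ such that $\|Ty\|_*\le\gamma[y]$ on $\cV$. Then $\|dPf\|\le C_\gamma\|df\|$ on $\cF_j$.
\end{lemma}

\begin{proof}
Here $(\widetilde Ty)_m=(1+O(1/N))(Ty)_m$. By \eqref{id}, the inner product of $\Dd y-Ty$ and $\Dd y+\widetilde Ty$ associated with $\|\cdot\|_*$ equals $-(F,\Dd y+\widetilde Ty)$. Taking real parts,
\[[y]^2-\|Ty\|_*^2-O(1/N)[y]^2\le C\|F\|[y].\]
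So $[y]\le C_\gamma\|F\|$, and then $\|U\|\le C_\gamma\|F\|$.
\end{proof}

\subsection{Blow-up}
A \emph{blow-up sequence} consists of $j_k\in\Z^n$ and $\Lambda_k>0$ such that $j_k'\to j'_\infty$ and $\Lambda_k/\langle j_k\rangle^2\to\infty$. We usually omit $k$. We put $x=\log(m/\Lambda)$, $\zeta=h+ix$ and $S=I_K+i\R$. For a sequence $p$ and a function $\phi$, define
\[p^\sharp(h,x)=m^{iJ}p_m(h)\quad(m\le\Lambda e^x<m+1),\qquad\phi^\flat_m(h)=m^{-iJ}\phi(h,\log(m/\Lambda)).\]
Let $\omega_\infty(h)=\int_{K\cap B_h}e^{j'_\infty\cdot t}d\sigma$ and $G=G_{j'_\infty}$, so that $G(\lambda)=\int e^{2\lambda h}\omega_\infty\,dh$. On $\{\chi=1\}$ we have $\omega_m\to\omega_\infty$ boundedly as $m,k\to\infty$. The zeros of $G_j$ and $G_{j'}$ differ by a real translation.

\begin{lemma}\label{int}
\begin{enumerate}[(a)]
\item Let $I'\subset I_K$ be compact and $|j'|\le C_0$. Then, for $L\ge1$, $\|1_{I'}1_{m\le L}\,y\|_*\le C\sqrt L\,\jj^{-1}[y]$.
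\item If $[y^k]$ is bounded along a blow-up sequence, then $(y^k)^\sharp$ is relatively compact in $L^2_{\rm loc}(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|y|^2=(y,y)$. For test sequences, integration by parts gives
\[|\Dd y|^2=|Dy|^2+|\sqrt m\,(y_m-y_{m-1})|^2 .\]
On compact subsets of $I_K$ we have $c\le\omega_m\le C$ for all $m$. After a cutoff in $h$ and \eqref{thin}, the sequences $y$, $Dy$, $\Dd y$ and $\sqrt m(y_m-y_{m-1})$ therefore have norm at most $C[y]$ over $I'$. Now (a) follows from
\[(Dy+\Dd y)_m=-2Jy_m+im(y_{m+1}-y_{m-1}).\]

For (b), consider a range $m\asymp\Lambda$ and put $Y_m=m^{iJ}(y_m+y_{m+1})/2$. In this range $\jj(y_{m+1}-y_m)\to0$ in norm, so $Y_m-m^{iJ}y_m\to0$. Moreover,
\begin{align*}
2Y_m'&=m^{iJ}\big((Dy)_m-(\Dd y)_{m+1}+(i-J)(y_{m+1}-y_m)\big),\\
2m(Y_m-Y_{m-1})&=-im^{iJ}(Dy+\Dd y)_m+o(1),
\end{align*}
where $o(1)$ is meant in norm. So the piecewise linear interpolants of $Y$ in $x$ are bounded in $W^1_{\rm loc}(S)$, and Rellich's theorem applies.
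\end{proof}

\begin{lemma}\label{lim}
Along a blow-up sequence, let $f^k,q^k$ satisfy \eqref{hodge}, and let $u^k=Pf^k$. Let $1_X$ be the indicator of $\{|x|\le X,\ \chi=1\}$. Let $\varpi(x)>0$ be continuous, and $\phi\in C_c^\infty(S)$. Suppose that, for every $X$,
\[\limsup\big(\|1_X\varpi u^k\|+\|1_X\varpi q^k\|_*\big)\le C,\qquad\|1_X(f^k-\phi^\flat)\|\to0 .\]
Then a subsequence of $(u^k)^\sharp$ converges weakly in $L^2_{\rm loc}(S)$ to a holomorphic function $\psi(\zeta)$ with $\varpi\psi\in L^2(S,\omega_\infty)$. For every entire $g$ with $g/\varpi\in L^2(S,\omega_\infty)$,
\begin{equation}\label{orth}
\iint_S(\psi-\phi)\,\bar g\,\omega_\infty\,dx\,dh=0 .
\end{equation}
\end{lemma}

\begin{proof}
For smooth $\phi_1$ with compact support in $x$, Taylor's formula gives
\[D\phi_1^\flat=((\partial_h+i\partial_x)\phi_1)^\flat+o(1),\qquad\Dd\phi_1^\flat=((-\partial_h+i\partial_x)\phi_1)^\flat+o(1),\]
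with uniform errors $O(\jj^2/\Lambda)$. The second formula shows that $\psi$ is holomorphic.

Let $\chi_1(h)$ be supported in $\{\chi=1\}$ and equal to $1$ near $h(K)$. Let $\chi_2(x)$ have compact support, with $\chi_2=1$ on $[-X,X]$ and $|\chi_2|,|\chi_2'|\le1$. For $p=(\chi_1\chi_2g)^\flat$ we have $\langle p,u^k-f^k\rangle=(Dp,q^k)$. Since $\omega_m\to0$ on the support of $\chi_1'$, in the limit we get
\[\Big|\iint_S\chi_2\,(\psi-\phi)\,\bar g\,\omega_\infty\Big|\le C\|\chi_2'g/\varpi\|_{L^2(S,\omega_\infty)} .\]
Let $X\to\infty$.
\end{proof}

\begin{lemma}\label{uniq}
In Lemma~\ref{lim}, suppose that $\phi=0$ and $\varpi\ge c(1+|x|)^{-2}e^{\min(s_1x,sx)}$, where $0\le s_1\le s$. If $G\ne0$ on $s_1\le\Im\lambda\le s$, then $\psi=0$.
\end{lemma}

\begin{proof}
By \eqref{asym}, $|G(\lambda)|\ge ce^{-C|\lambda|}$ on a slightly larger strip. For $\zeta_0\in S$ and $\epsilon>0$, put
\[\Gamma(\zeta)=\int_{\Im\lambda=s_1}e^{\lambda(\zeta+\zeta_0)-\epsilon\lambda^2}\,\frac{d\lambda}{G(\lambda)} .\]
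Moving the contour gives $|\Gamma(h-ix)|\le Ce^{\min(s_1x,sx)-c|x|}$, for $h$ in bounded sets. So we may take $\overline{g(\zeta)}=\Gamma(\bar\zeta)$ in \eqref{orth}. For each $h$, write $\bar\zeta=2h-\zeta$ and move the vertical line of integration to $\Re\zeta=\Re\zeta_0$. Then integrate in $h$, using
\[\int\Gamma(2h-\zeta)\,\omega_\infty(h)\,dh=\sqrt{\pi/\epsilon}\;e^{(\zeta-\zeta_0)^2/4\epsilon}.\]
We obtain $\int\psi(\zeta_0+ix)e^{-x^2/4\epsilon}dx=0$ for all $\epsilon>0$. Hence $\psi(\zeta_0)=0$.
\end{proof}

\section{Proof of Theorems \ref{irreg} and \ref{reg}}\label{s6}

The following a priori estimate serves both theorems.

\begin{proposition}\label{apriori}
Consider basic weights in one of two cases:
\begin{enumerate}[(A)]
\item $j$ is fixed, $b=\infty$, and $G_j\ne0$ on the line $\Im\lambda=s$;
\item $E=K$, $s<\nu(K)$, $|j'|\le C_0$, and $b<\infty$.
\end{enumerate}
For large $M$ there is $C$ such that $\|dPf\|\le C\|df\|$ whenever $f\in\cF_j$ and the left side is finite. In case (B), $C$ is independent of $j$ and $b$.
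\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that, for each $R$,
\begin{equation}\label{low}
\|1_{m\le R\jj^2}\,dPf\|\le C_R\|df\| .
\end{equation}
In case (A) this is trivial. In case (B), let $d^0$ be the basic weight obtained by replacing $b$ with $\min\{b,\log^+(c\jj^2/N)\}$. Its coefficients $\delta_m$ vanish for $m\ge c\jj^2$. By Lemma~\ref{wt} with $\vartheta=\frac14$ and Lemma~\ref{int}(a), its operator $T$ satisfies $\|Ty\|_*\le(\frac14+C\sqrt c)[y]$. For small $c$, Lemma~\ref{coer} gives $\|d^0Pf\|\le C\|d^0f\|$. Since $d^0\le d$, and $d\le C_Rd^0$ for $m\le R\jj^2$, we obtain \eqref{low}.

\emph{Step 2.} Fix $\vartheta,\varepsilon>0$ small in terms of $C_*$. Take $I'$ from Lemma~\ref{wt}, and fix $M$ large. Suppose the estimate fails. Then there are sequences $j,b,f$, indexed by $k$, such that $u=Pf$ has $\|du\|=1$ while $\|df\|\to0$. By \eqref{low}, there are $R_k\to\infty$ and $\epsilon_k\to0$ such that $\|df\|$ and $\|1_kdu\|$ are at most $\epsilon_k$. Here $1_k$ is the indicator of $\{m\le R_k\jj^2\}$.

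Let $l_\beta=(1+\varepsilon|x_m-\beta|)^{-2}$. We have $\int l_\beta\,d\beta=2/\varepsilon$ and $\int l_\beta^2\,d\beta=2/(3\varepsilon)$. Integrating in $\beta$ thus shows that some $\beta=\beta_k$ satisfies
\[\|l_\beta^{1/2}du\|^2+\epsilon_k^{-2}\big(\|l_\beta df\|^2+\|l_\beta1_kdu\|^2\big)<6\|l_\beta du\|^2 .\]
Replace $d$ by the weight $l_\beta d$, and normalize again. With the notation of \eqref{id}, we now have
\begin{equation}\label{tight}
\|U\|=1,\qquad\|F\|+\|1_kU\|\to0,\qquad\|(1+\varepsilon|x_m-\beta|)U\|^2\le6 ,
\end{equation}
and $[y]\le2C_*$. It follows that $\Lambda=Ne^\beta$ satisfies $\Lambda/\jj^2\to\infty$. Passing to a subsequence, we have a blow-up sequence along which $b-\beta$ converges in $[-\infty,\infty]$.

\emph{Step 3.} Let $d_*=e^{s\min(\beta,b)}$. On $\{\chi=1\}$, the ratios $d/d_*$ converge locally uniformly to a function $\varpi(x)$ as in Lemma~\ref{uniq}, with $s_1=s$ in case (A) and $s_1=0$ in case (B). The function $G$ has no zero in the corresponding strip. In case (B) this follows from Hurwitz's theorem. Apply Lemmas~\ref{lim} and~\ref{uniq} to $d_*f$, using $\|y\|_*\le C$. They show that, along a subsequence, $U^\sharp\to0$ weakly in $L^2_{\rm loc}(S)$.

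On the other hand, \eqref{id} gives
\[1-o(1)=\|U\|^2-\langle U,F\rangle=-(U,Ty+\widetilde Ty).\]
We split the right side into four parts.
\begin{itemize}
\item The set $I\setminus I'$ contributes at most $2C_*\vartheta$.
\item On $I'\setminus I_K$ we have $\chi=0$, so $|\delta|,|\tilde\delta|\le C\varepsilon$. The contribution is at most $CC_*\varepsilon$.
\item The region $|x_m-\beta|>X$ contributes at most $C/(1+\varepsilon X)$, by \eqref{tight}.
\item On the remaining compact part of $S$, the coefficients $\delta,\tilde\delta$ converge boundedly almost everywhere. By Lemma~\ref{int}(b), $(Ty+\widetilde Ty)^\sharp$ is relatively compact in $L^2$ there. So this contribution tends to $0$.
\end{itemize}
For large $X$ the first three parts add up to less than $\frac12$, a contradiction.
\end{proof}

Next is a quantitative form of Barrett's scaling argument.

\begin{lemma}\label{nec}
Fix $j$. Suppose that, for all $\phi\in C_c^\infty(S)$ supported in $|x|<1$,
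\[\limsup_{\Lambda\to\infty}\|1_{\{\chi=1\}}(m/\Lambda)^sP\phi^\flat\|\le C_1\|\phi\|_{L^2(S,\omega_\infty)} .\]
Then $G_j\ne0$ for $|\Im\lambda|<s+c$, where $c>0$ depends only on $C_1$, $s$ and $h(K)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lim} with $f^k=\phi^\flat$ and $\varpi=1$. The limit satisfies $\|e^{\sigma x}\psi\|\le(1+C_1)\|\phi\|$ for $0\le\sigma\le s$, with norms in $L^2(S,\omega_\infty)$. For $0<\Im\lambda<s$, the integral $\hat\psi(\lambda)=\int\psi(\zeta)e^{-\lambda\zeta}dx$ is independent of $h$. Take $\bar g=e^{\lambda\bar\zeta+\epsilon\bar\zeta^2}$ in \eqref{orth}, and let $\epsilon\to0$. This gives
\[\Phi(\lambda):=\iint_S\phi\,e^{\lambda\bar\zeta}\omega_\infty=G(\lambda)\hat\psi(\lambda).\]
By Plancherel's theorem, for $0<\sigma<s$,
\[\int_\R\frac{|\Phi(\xi+i\sigma)|^2\,G(\xi)}{|G(\xi+i\sigma)|^2}\,d\xi\le2\pi(1+C_1)^2\|\phi\|^2 .\]
This extends to all $\phi\in L^2(S,\omega_\infty)$ supported in $|x|\le1$.

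Let $G(\lambda_0)=0$ and $\xi_0=\Re\lambda_0$. Take $\phi=e^{(\xi_0-i\sigma)\zeta}1_{|x|<1}$. Then $\|\phi\|^2=\Phi(\xi_0+i\sigma)\asymp G(\xi_0)$. On $|\xi-\xi_0|\le1$, both $|\Phi'(\xi+i\sigma)|$ and $|G'|$ are at most $CG(\xi_0)$. Hence
\[\int_{|\xi-\xi_0|<c_1}|\xi+i\sigma-\lambda_0|^{-2}d\xi\le C ,\]
where $c_1$ and $C$ depend only on $C_1$, $s$ and $h(K)$. So $|\sigma-\Im\lambda_0|\ge c$ for every $\sigma\in(0,s)$. The zeros of $G$ are symmetric about $\R$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{irreg}]
(i) Suppose that $P$ is bounded on $W^s$, $s>0$. Fix $j$ and $\phi$ as in Lemma~\ref{nec}. The function $\phi^\flat$ is smooth on $\overline\Omega$. In the coordinates $(\tau,t,\theta)$, a derivative in $\tau$ costs a factor $O(m)$, while derivatives in $t$ or $\theta$ cost factors independent of $\Lambda$. Since $\omega_m\to\omega_\infty$, for integers $k$ we have
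\[\limsup_{\Lambda\to\infty}\Lambda^{-k}\|\phi^\flat\|_{W^k}\le C_k\|\phi\|_{L^2(S,\omega_\infty)},\]
with $C_k$ independent of $j$ and $\phi$. By interpolation, the same holds with $s$ in place of $k$. By Lemma~\ref{sob}, the hypothesis of Lemma~\ref{nec} holds with $C_1$ independent of $j$. Therefore $\nu(K)\ge s+c$.

(ii) Choose $j$ such that $G_j$ has a zero with $0<\Im\lambda<s$. Decreasing $s$ slightly, we may assume that we are in case (A) of Proposition~\ref{apriori}. Put
\[\mathcal X=\{f\in\cF_j:\|df\|<\infty\},\qquad\mathcal Y=\{f\in\mathcal X:Pf\in\mathcal X\}.\]
By Proposition~\ref{apriori}, $\mathcal Y$ is closed in $\mathcal X$. If $\mathcal Y=\mathcal X$, the same proposition would give the hypothesis of Lemma~\ref{nec}, contradicting the choice of $j$. So there is a nonzero sequence $g$ with $\|g/d\|<\infty$ and $\langle g,f\rangle=0$ for all $f\in\mathcal Y$.

For test sequences $q$, we have $P(\Dd q/\omega)=0$, so $\Dd q/\omega\in\mathcal Y$. Hence $Dg=0$. Since $d_m\le Cm^s$, the series associated with $g$ converges in $L^2_{\rm loc}(\Omega)$ to a nonzero holomorphic function.

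Given $Z\in\Omega$, the mean value property provides $f_Z\in C_c^\infty(\Omega)$ with $\langle u,f_Z\rangle=u(Z)$ for all holomorphic $u$. Then $Pf_Z=\mathcal K(\cdot,Z)$. If this function is in $W^s$, then $\Pi_jf_Z\in\mathcal Y$ by Lemma~\ref{sob}, and so $g(Z)=0$.

The last assertion of the theorem follows from Kohn's formula $P=1-\db^*N_1\db$.
\end{proof}

For Theorem~\ref{reg} we must still treat large $|j'|$, which occurs only if $n\ge2$. The mass then concentrates near $\partial K$. This is where $\ell(K)$ enters.

\begin{lemma}\label{face}
Let $E=K$ and $0<\kappa<\pi/\ell(K)$, and let $I'\subset I_K$ be compact. There are $C_0,M_0$ such that, if $|j'|\ge C_0$, then
\[\|1_{I'}1_{m\ge M_0\jj}\,q\|_*\le\kappa^{-1}[q]\qquad(q\in\cV).\]
\end{lemma}

\begin{proof}
By compactness, we may assume that $j'/|j'|$ is as close as we like to a fixed unit vector $e\perp a$. The function $H(h)=\max\{e\cdot t:t\in K\cap B_h\}$ is concave and continuous on $h(K)$. It is not affine on any interval longer than $\ell(K)$. Fix $\kappa<\kappa_1<\kappa_2<\pi/\ell(K)$. We can choose points $h_0<\dots<h_r$, with gaps less than $\pi/\kappa_2$, such that $h(K)\subset(h_0,h_r)$ and $h_1,\dots,h_{r-1}\in I_K\cap\operatorname{supp}H''$.

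On each gap, solve $\Phi_0''+\kappa_2^2\Phi_0=0$ with value $1$ at both ends. Then $\Phi_0>0$, and $\Phi_0''+\kappa_2^2\Phi_0$ is a sum of positive point masses at $h_1,\dots,h_{r-1}$. Replace each of them by a multiple of $-H''$ restricted to a tiny interval around that point, with the same mass. Solve the equation again with the same data at $h_0$. The new solution $\Phi_0$ is uniformly close to the old one, hence positive. It satisfies $\Phi_0''+\kappa_2^2\Phi_0\le-LH''$ on $I_K$, for some $L>0$.

Thus $\Psi=\Phi_0+LH$ satisfies $-\Psi''\ge\kappa_2^2(\Psi-LH)>0$ on $I_K$. Replace $\Psi$ by tangent lines outside a compact interval of $I_K$ containing $I'$ in its interior. Then mollify, and subtract a small multiple of $h^2$. We obtain a smooth $\Psi$ on $\R$ with
\[\Psi''<0,\qquad\Psi>LH\ \text{ on }h(K),\qquad-\Psi''>\kappa_1^2(\Psi-LH)\ \text{ on }I'.\]

The function $\Phi(t)=\Psi(a\cdot t)-Le\cdot t$ is positive on the closure of a convex neighborhood $O\Subset B$ of $K$. It satisfies the hypothesis of Lemma~\ref{horm}(b), with $\varkappa^2=-\Psi''/\Phi$. For some $\epsilon>0$, we have $\varkappa\ge\kappa_1$ at the points of $O$ where $h\in I'$ and $e\cdot t\ge H(h)-\epsilon$.

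For $h\in I'$, the set $K\cap B_h\cap\{e\cdot t>H(h)-\epsilon/2\}$ has measure bounded below. So, if $j'/|j'|$ is close to $e$,
\[\mathbb P_{m,h}\{e\cdot t<H(h)-\epsilon\}\le Ce^{-\epsilon|j'|/4}.\]
Hence $\omega_m^\varkappa\le(\kappa_1^{-2}+o(1))\,\omega_m$ on $I'$, as $|j'|\to\infty$. By \eqref{conc}, we also have $\omega_m^O\ge(1-o(1))\,\omega_m$ as $M_0\to\infty$, for $h$ in a neighborhood $V$ of $h(K)$ and $m\ge\sqrt{M_0}\jj$.

Let $\chi_3\in C_c^\infty(V\cap h(O))$ take values in $[0,1]$ and equal $1$ near $h(K)$. Let $\chi_4(m)$ increase from $0$ to $1$, linearly in $\log m$, between $\sqrt{M_0}\jj$ and $M_0\jj$. For a test sequence $q$, Lemma~\ref{off}, \eqref{thin} and \eqref{conc} give
\[[\chi_3\chi_4q]\le\big(1+CM_0^{-1/4}+C/\log M_0\big)[q].\]
Now apply Lemma~\ref{horm}(b) to $\chi_3\chi_4q$, and recall that $\kappa<\kappa_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reg}]
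Let $0<s<\nu_*(K)$. Choose $\kappa\in(s,\pi/\ell(K))$ and $\vartheta>0$ such that
\[\gamma=\vartheta+(1+\vartheta)(s+\vartheta)/\kappa<1 .\]
Take $I'$ from Lemma~\ref{wt} and $C_0$ from Lemma~\ref{face}. Let $M$ be large, and let $d$ be a basic weight with $b<\infty$. Then $0\le\delta_m\le s+\vartheta$.

If $|j'|\ge C_0$, those two lemmas give $\|Ty\|_*\le\gamma[y]$, and Lemma~\ref{coer} applies. If $|j'|\le C_0$, Proposition~\ref{apriori}(B) applies; its finiteness hypothesis holds because $d$ is bounded. In both cases $\|dPf\|\le C\|df\|$, uniformly in $j$ and $b$. Letting $b\to\infty$, we get
\[\|(m+\jj)^sPf\|\le C\|(m+\jj)^sf\|\qquad(f\in\cF_j).\]
By Lemma~\ref{sob}, $P$ is bounded on $W^s(\Omega)$.

We turn to the second assertion. If $\nu_*(K)=\nu(K)$, it follows from Theorems~\ref{exist} and~\ref{irreg}. Otherwise put $s=\pi/\ell(K)$. Let $\Sigma\subset\partial K$ be a segment realizing $\ell(K)$, and let $e$ be an outward normal to $K$ at its midpoint. Let $K_k$ be the convex hull of $K$ and $\Sigma+e/k$. These bodies decrease to $K$, and $\nu(K_k)\le s$ by Proposition~\ref{expo}(a).

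Let $\eta_k$ be the function given by Theorem~\ref{exist} for $K_k$. We choose constants $c_k>0$ inductively. The function $\eta^k=\sum_{i\le k}c_i\eta_i$ is admissible, with zero set $K_k$. Let $\Omega_k$ be its domain and $P_k$ the Bergman projection. By Theorem~\ref{irreg}(i), there are $f_k\in C_c^\infty(\C^{n+1})$ and an open set $V_k\Subset\Omega_k$ with
\[\|P_kf_k\|_{W^s(V_k)}>k\|f_k\|_{W^s(\C^{n+1})} .\]
Here we use Sobolev--Slobodeckij norms, which increase with the domain.

If subdomains of $\Omega_k$ eventually contain each compact subset, their Bergman projections of $f_k$ converge locally uniformly to $P_kf_k$. Indeed, any weak limit is in $A^2(\Omega_k)$ and differs from $f_k$ by a function orthogonal to $A^2(\Omega_k)$. So the displayed inequality persists if $\eta^k$ is increased by a sufficiently small amount. If the $c_k$ decrease fast enough, then $\eta=\sum c_k\eta_k$ is admissible, its zero set is $K$, and its projection satisfies all these inequalities. That projection is unbounded on $W^s$ and, by interpolation with $L^2$, on all higher Sobolev spaces.
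\end{proof}

\section{Closing remarks}

For $n\ge3$ the two exponents can differ. For the cube $[-\mu,\mu]^n$ and $a=(1,\dots,1)$, we have $\nu=\pi/(2\mu)$ and $\nu_*=\pi/(2(n-1)\mu)$. In such cases we have shown that the critical exponent of every domain with $E=K$ lies in $[\nu_*,\nu]$, and that the value $\nu_*$ occurs. We have not computed it for each individual $\eta$. If $E$ is disconnected, we prove only Theorem~\ref{irreg}.

Theorem~\ref{irreg} answers the question of \cite{CD} affirmatively for the worms considered here, whose cores have every dimension. Our proof uses the rotations in $w$ throughout, and it does not settle that question for general Stein cores.

\end{document}
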